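\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\Le}{L_{\rm env}}
\newcommand{\De}{D_{\rm env}}
\newcommand{\Pe}{\Phi_{\rm env}}
\newcommand{\cD}{\mathcal D}
\newcommand{\bD}{\bar{\mathcal D}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\iip}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title[The correction to tagged particle diffusion]{Kob--Andersen lattice gases: the exact correction to tagged particle diffusion}
\author{Claude}
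\date{Autonomous unpublished manuscript}

\begin{abstract}
The Kob--Andersen (KA) models are exclusion processes on $\Z^d$ in which a particle may jump only if it has at least $s$ empty neighbors before and after the jump. Blondel and Toninelli proved that at equilibrium a tagged particle converges, under diffusive rescaling, to a non-degenerate Brownian motion. We determine the leading correction to this diffusive behavior. For all $2\le s\le d$ and all densities, the velocity autocorrelation of the tracer is asymptotic to $-At^{-1-d/2}$. The amplitude $A$ is explicit in terms of the self-diffusion and bulk diffusion coefficients, and it never vanishes. Consequently the mean square distance between the tracer and its approximating martingale grows like $\log t$ for $d=2$ and stays bounded for $d\ge3$.
\end{abstract}
\maketitle

{\sl MSC subject classifications}: 60K35, 60J27

{\sl Keywords}: Kawasaki dynamics, tagged particle, kinetic constraints, long time tails

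\section{Introduction}

A kinetically constrained lattice gas (KCLG) is an exclusion process in which a jump is suppressed unless there are enough vacancies nearby. Bernoulli product measures remain reversible, but the rates are degenerate and there are blocked configurations. The standard example is the Kob--Andersen (KA) model \cite{KA}, designed to imitate caging in a dense liquid. It is cooperative: no finite group of vacancies can travel through an otherwise full lattice. A tracer can therefore be trapped for a long time. One would like to know whether it eventually diffuses, and how fast the diffusive regime sets in. We first review what is known.

\smallskip\noindent\emph{KA models.}
Ergodicity at every density $\rho<1$ was established in \cite{TBF,CMRT}. Blondel and Toninelli \cite{BT} proved that the self-diffusion coefficient $D(\rho)$ is positive, and Ertul and Shapira \cite{ES} estimated it as $\rho\to1$. The relaxation time in a box with sources is diffusive \cite{MST}, and hydrodynamics with softened constraints is studied in \cite{Sh}. For a coordinate of the tracer, these works and the theory of Kipnis and Varadhan \cite{KV} give a variance $2Dt+o(t)$. We know of no better error term in the literature on cooperative KCLG.

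\smallskip\noindent\emph{Non-degenerate models.}
For hard core lattice gases, van Beijeren and Kutner \cite{vBK} predicted a negative tail of order $t^{-1-d/2}$ in the velocity autocorrelation. In static uniformly elliptic media, upper bounds of this order are proved in \cite{GNO,GO}. For non-gradient particle systems with rates bounded below, \cite{GGM,FGW} give algebraic rates, with a non-explicit exponent, for the finite volume approximations of the bulk diffusion coefficient.

\smallskip
Here we find the exact tail for every KA model at every density (Theorem \ref{mainth}). In particular the error $o(t)$ is asymptotic to $2A\log t$ when $d=2$ and converges when $d\ge3$. Thus traps do not change the exponent. The constraint enters the leading correction only through $D$, its derivative, and the bulk coefficient.

Our strategy is to compare the environment seen from the tracer with the environment seen from an \emph{independent} random walk. Several ideas are borrowed. Moving empty walls through a configuration goes back to \cite{TBF} and is used in \cite{BT,MST,ES}. Our localization estimate is a version of the cutoff estimate of \cite{JLQY} which needs no lower bound on the rates. The comparison follows the semigroup approach of Gloria and Otto \cite{GO} and uses an analogue of the homogenization commutator of \cite{DGO}. Reducing a Poincar\'e inequality to long exchanges is classical \cite{Q}.

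The paper is organized as follows. Section \ref{model} contains the definitions and results. In Section \ref{frames} we bound the cost of exchanging two distant sites. Section \ref{aux} introduces the auxiliary dynamics, and Section \ref{comparison} compares it with the true one. Section \ref{longtime} describes its long time behavior. In Section \ref{amplitude} we show that the amplitude is positive and conclude.

\section{Model and results}\label{model}

Fix $2\le s\le d$ and $\rho\in(0,1)$, and put
\[
\kappa=\rho(1-\rho),\qquad \gamma=\tfrac12+\tfrac d4 .
\]
Let $\mu$ be the $\rho$-Bernoulli measure on $\Omega=\{0,1\}^{\Z^d}$, let $\Omega_0=\{\eta(0)=1\}$ and $\mu_0=\mu(\cdot|\Omega_0)$. We write $\ip{\cdot,\cdot}$ and $\|\cdot\|$ for the scalar product and norm of $L^2(\mu)$. \emph{Functions on $\Omega_0$ are extended by zero to $\Omega$.} The sup norm on $\Z^d$ is $|x|$, and $\Lambda_k=\{|x|\le k\}$. We set $(\tau_z\eta)(x)=\eta(x+z)$, $\tau_zf=f\circ\tau_z$, and
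\[
\nabla_i=\tau_{e_i}-1,\qquad \nabla_i^*=\tau_{-e_i}-1,\qquad \Delta=-\sum_i\nabla_i^*\nabla_i .
\]
A prime on a function of $\rho$ denotes its derivative.

For a bond $b$, let $x^b$ and $\eta^b$ be the images of a site and of a configuration under the transposition of its endpoints. Let $c_b(\eta)=1$ if exactly one endpoint is occupied and that particle has at least $s$ empty neighbors both in $\eta$ and in $\eta^b$. Otherwise let $c_b(\eta)=0$. When $y\sim0$, a subscript $y$ in place of a bond stands for $\{0,y\}$. The KA process has generator
\[
\Le=\sum_bL_b,\qquad L_bf=c_b\,[f(\eta^b)-f(\eta)].
\]
Start it from $\mu_0$ and let $X_t$ be the position of the particle initially at $0$. The environment seen from this particle is reversible for $\mu_0$. Its generator and Dirichlet form are
\[
L=\sum_b\partial_b,\qquad \partial_bf=\eta(0)c_b\,[f(\tau_{0^b}\eta^b)-f(\eta)],\qquad \cD(f)=\frac12\sum_b\|\partial_bf\|^2 .
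\]
Define the drift, its evolution and its autocorrelation by
\[
V=\eta(0)(c_{e_1}-c_{-e_1}),\qquad u_t=e^{tL}V,\qquad \Phi(t)=\mu_0(Vu_t)=\int e^{-tx}\nu(dx),
\]
where $\nu$ is the spectral measure of $V$. Note that $\|u_t\|^2=\rho\,\Phi(2t)$ and that the function $u_t$ does not depend on $\rho$.

\begin{proposition}[\cite{KV,DFGW,BT}]\label{known}
The environment seen from the tracer is ergodic, and $\e X_{\e^{-2}t}$ converges in law to $\sqrt{2D}B_t$, where $B$ is a standard Brownian motion and
\[
D=\mu_0(c_{e_1})-\int_0^\infty\Phi(t)\,dt>0 .
\]
Moreover $X_t\cdot e_1=M_t+Y_t$, where $M$ and $Y$ are additive functionals, $M$ is a martingale of variance $2Dt$, and
\begin{equation}\label{msd}
\mathbb E(X_t\cdot e_1)^2-2Dt=\mathbb E\,Y_t^2=2\int_0^\infty\min(\sigma,t)\,\Phi(\sigma)\,d\sigma .
\end{equation}
\end{proposition}

The inequality $D>0$ is the main theorem of \cite{BT}. By \eqref{msd}, the velocity autocorrelation $\frac12\frac{d^2}{dt^2}\mathbb E(X_t\cdot e_1)^2$ equals $-\Phi(t)$.

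Let $j_i=c_{e_i}(\eta(0)-\eta(e_i))=-L_{e_i}\eta(0)$ be the current, and let $\iip{f,g}=\sum_z{\rm Cov}_\mu(f,\tau_zg)$. The bulk diffusion coefficient is given by the Green--Kubo formula \cite[II.2.2]{S}:
\[
\kappa\De=\tfrac12\mu(c_{e_1})-\int_0^\infty\Pe(t)\,dt,\qquad \Pe(t)=\iip{j_1,e^{t\Le}j_1}.
\]
Since $e^{t\Le}$ is a symmetric contraction for $\iip{\cdot,\cdot}$, the function $\Pe$ is non-negative and non-increasing. The Cauchy--Schwarz bound $\iip{j_1,f}^2\le\frac12\mu(c_{e_1})\iip{f,-\Le f}$ gives $\De\ge0$. In particular $t\,\Pe(t)\to0$.

\begin{theorem}\label{mainth}
Let $2\le s\le d$. The function $D$ is $C^1$ on $(0,1)$, and for every $\rho\in(0,1)$
\[
\lim_{t\to\infty}t^{1+d/2}\,\Phi(t)=A:=\frac{2\pi(1-\rho)}{\rho}\,\frac{\big(\De-(\rho D)'\big)^2}{\big(4\pi(D+\De)\big)^{1+d/2}} .
\]
Furthermore $\De-(\rho D)'\ge\rho^2D^2$, so that $A>0$.
\end{theorem}

\begin{corollary}\label{cor}
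As $t\to\infty$, the quantity \eqref{msd} equals $(2A+o(1))\log t$ if $d=2$, and
\[
2\int_0^\infty\sigma\,\Phi(\sigma)\,d\sigma-\frac{8A+o(1)}{d(d-2)}\,t^{1-d/2}\qquad\text{if }d\ge3 .
\]
Also, the convergence of $\e X_{\e^{-2}t}$ to $\sqrt{2D}B_t$ holds for $\mu_0$-almost every fixed initial configuration.
\end{corollary}

We end this section with some conventions and two identities. Constants $C,c>0$ may change from line to line. In Sections \ref{frames}--\ref{comparison} they are uniform for $\rho$ in compact subsets of $(0,1)$.

Let $\osc_xf$ be the largest change of $f$ caused by flipping $\eta(x)$. A continuous $f$ is \emph{quasi-local} if $\osc_xf$ decays exponentially in $|x|$. Such functions have exponentially decaying covariances and satisfy $\kappa\,\mu(f)'=\sum_x\ip{f,\eta(x)-\rho}$. By the usual finite speed of propagation, each Markov semigroup $U_t$ considered below preserves quasi-locality, and for local $f$
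\begin{equation}\label{speed}
\osc_x(U_tf)\le C\min(1,e^{Ct-|x|}).
\end{equation}

If $u$ vanishes outside $\Omega_0$ and $y\sim0$, then $L_yu-\partial_yu=c_y\,(u-\tau_yu)(\eta^{0y})$. This expression for $y=-e_i$ is $-\tau_{-e_i}$ applied to the one for $y=e_i$. Hence
\begin{equation}\label{identity}
Lu=\Le u+\sum_i\nabla_i^*(L_{e_i}u-\partial_{e_i}u).\qquad\text{Also, }\ V=j_1-\nabla_1^*\big(\eta(e_1)c_{e_1}\big).
\end{equation}

Call a family $(\alpha_b)$ \emph{antisymmetric} if $\alpha_b$ vanishes unless $\eta(0)c_b=1$, and changes sign when the transition $\eta\to\tau_{0^b}\eta^b$ is reversed. If in addition $\sum_b\|\alpha_b\|_\infty<\infty$, reversibility gives, for bounded $f$ and $G$,
\begin{equation}\label{ibp}
\frac12\sum_b\ip{\alpha_b\,\partial_bf,G}+\frac12\sum_b\ip{\alpha_b\,\partial_bG,f}=-\Big\langle\sum_b\alpha_b,fG\Big\rangle .
\end{equation}

\section{Frameability and exchange of distant sites}\label{frames}

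Jumps allowed for $s=d$ are allowed for smaller $s$, so we build all paths with $s=d$. Particles carry labels. By jumps \emph{inside} a set $W$ we mean jumps along bonds of $W$ which are allowed even if $W^c$ is full. Such jumps can always be undone.

A cube is \emph{frameable} if jumps inside it can empty its interior boundary. A configuration in a $(d-1)$-dimensional box $\Sigma$ is \emph{erodible} if its particles can be deleted one at a time, each having at least $d-1$ empty neighbors in $\Sigma$ when deleted. This is the case when the $d-1$ upper faces of $\Sigma$ are empty: delete in decreasing lexicographic order. We use two known facts.
\begin{itemize}
\item[(F)] A $d$-dimensional cube of side $m$ is frameable with probability tending to $1$ as $m\to\infty$ \cite[Lemma 3.4]{CMRT}.
\item[(E)] A $(d-1)$-dimensional cube of side $m$ is erodible with probability at least $1-Ce^{-cm}$. This is Schonmann's bound for bootstrap percolation \cite[Section 3]{Sch}.
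\end{itemize}

\begin{lemma}\label{wall}
Let $\Sigma$ have all sides at least $3$, and let $w\in\{2,4\}$. Suppose that in $\{0,\dots,w\}\times\Sigma$ the layer $w$ is erodible and the other layers are empty. Then jumps inside this box can transfer the particles to any erodible configuration of layer $0$ with the same number of particles. If $w=4$, the destination of each particle can be prescribed.
\end{lemma}

\begin{proof}
Take the particles out in their order of deletion, and fill the target sites in the reverse of theirs. At its initial and final sites the moving particle has $d-1$ empty neighbors in its layer and one in the corridor $\{1,\dots,w-1\}\times\Sigma$. If $w=4$, every site of the corridor has at least $d$ neighbors in it, so the particle can cross. If $w=2$, this holds except at the corners of $\Sigma$. The particle needs a corner only on entering or leaving, and then its initial or final site is the missing empty neighbor.

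If $w=4$, a particle can wait at an interior site of the corridor while the next one overtakes it. Indeed the neighbors of an interior site are not corners of the corridor, so they have at least $d+1$ neighbors in it. Going back and forth, these transpositions generate all assignments.
\end{proof}

Pave $\Z^d$ by cubic \emph{blocks} of side $m^2$. A block is \emph{good} if, for each direction, jumps inside it can empty its first four layers in that direction. Otherwise it is \emph{bad}. Removing particles preserves goodness. For a box $\cR$ made of blocks, let $\cR^+=\cR+m^2\{0,1\}^d$.

\begin{lemma}\label{blocks}
(i) A block is bad with probability at most $Ce^{-cm}$.

(ii) If the blocks of $\cR^+\setminus\cR$ are good, then jumps inside $\cR^+$ realize any permutation of the sites of $\cR$, all other particles returning to their places.
\end{lemma}

\begin{proof}
(i) Fix a direction and split the block into parallel tubes, each a row of $m$ cubes of side $m$. By (F), (E) and independence, outside an event of probability $Ce^{-cm}$ all layers of all tubes are erodible, and each tube contains two disjoint pairs of consecutive frameable cubes. Frame these cubes. All layers are still erodible, and each tube now has two disjoint empty walls of thickness $2$. Lemma \ref{wall} brings them to the beginning of the tube.

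(ii) Write $\cR=\prod_i[1,a_i]$ and $\cR_4=\prod_i[1,a_i+4]$. Jumps inside the good blocks empty $\cR_4\setminus\cR$, and we undo them at the end. It suffices to transpose two neighbors $x,y\in\cR$. Slice $\cR_4$ in a direction orthogonal to $x-y$. All layers are erodible and the last four are empty. By Lemma \ref{wall}, bring this wall next to the layer of $x$ and $y$, and send that layer across the wall and back with $x,y$ transposed. Then undo the motion of the wall.
\end{proof}

The tracer may lie deep in a bad region. The next lemma frees it by carrying the bad blocks away one at a time. Below, $u$ is a bounded function on $\Omega_0$ and $g$ is a bounded function on $\Omega$.

\begin{lemma}\label{local}
For large integers $h$ there is an event $\cG_h$, depending on the sites of $\Lambda_{h^3}$, such that $\mu(\cG_h^c)\le e^{-h}$ and, uniformly in $u$, $g$ and $|z|\le h^2$,
\begin{align*}
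\|\mathbf 1_{\cG_h}\eta(0)\eta(z)(\tau_zu-u)\|^2&\le e^{o(h)}\cD(u),\\
\|\mathbf 1_{\cG_h}(g(\eta^{0z})-g)\|^2&\le e^{o(h)}\sup_b\|L_bg\|^2 .
\end{align*}
\end{lemma}

\begin{proof}
Take $m=\lceil h^{1/(4d)}\rceil$ and index the blocks by $i\in\Z^d$, the origin lying in block $0$. Let $\cG_h$ be the event that at most $h/\sqrt m$ blocks with index in $\Lambda_{5h^2}$ are bad. Then
\[
\mu(\cG_h^c)\le(Ch^{2d}e^{-cm})^{h/\sqrt m}\le e^{-h}.
\]
On $\cG_h$ there are at most $(Ch^{2d})^{h/\sqrt m}=e^{o(h)}$ possibilities for the set of these bad blocks, so we may fix this set. By the pigeonhole principle there is $a\in[h^2,4h^2]$ such that no index in $\Lambda_{a+3h}\setminus\Lambda_a$ is bad.

Mark the bad blocks in $\Lambda_a$ and the one or two \emph{special} blocks containing $0$ and $z$. There are $k\le h$ marked blocks. Move them one after another, in decreasing lexicographic order, by exchanging the contents of adjacent blocks. A marked block first moves in direction $e_1$ to the hyperplane $i_1=a+1$. If it is not special, it then moves within this hyperplane to $(a+1)e_1$, and along $e_1$ to the farthest unused position among $(a+1+2n)e_1$, $1\le n\le k$. The special blocks go in the same way, through $(a+1)e_1+2e_2$, to $(a+5)e_1+2e_2$ and $(a+3)e_1+2e_2$.

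Lemma \ref{blocks}(ii) applies to each exchange. Indeed the marked blocks still waiting are lexicographically smaller than the moving one, and the parked ones are never in $\cR^+$. The lemma also applies at the end to the row of three blocks between the two special parking positions, inclusive. There we transpose the images of $0$ and $z$, and then we undo all block exchanges. The net effect is the transposition of $0$ and $z$, labels included.

We have used at most $h^C$ deterministic permutations, each preserving $\mu$ and each realized inside a set $W$ with $|W|\le C\sqrt h$. Given the state outside $W$, the pair (tracer position, configuration) takes at most $N=(|W|+1)2^{|W|}=e^{o(h)}$ values. A shortest allowed path realizing one permutation on this pair has length at most $N$. Each transition is used by at most $N$ initial states, and all states on a path have the same weight. Now apply the Cauchy--Schwarz inequality along these paths, to the function $(x,\eta)\mapsto u(\tau_x\eta)$ or to $g$. In the first case, the transitions made with the tracer at a given site contribute at most $2\cD(u)$, by translation invariance.
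\end{proof}

Let $y(\eta)$ be the first occupied site among $0,e_1,2e_1,\dots$, and set $\tilde u(\eta)=u(\tau_{y(\eta)}\eta)$. Thus $u=\eta(0)\tilde u$.

\begin{proposition}\label{long}
For every $K$ there is $C$ such that, for $r\ge1$ and $|z|\le r$,
\begin{align}
\|\tau_z\tilde u-\tilde u\|&\le Cr\,\cD(u)^{1/2}+Cr^{-K}\|u\|_\infty,\label{longa}\\
\|g(\eta^{0z})-g\|&\le Cr\sup_b\|L_bg\|+Cr^{-K}\|g\|_\infty.\label{longb}
\end{align}
\end{proposition}

\begin{proof}
Let $f$ be one of the two increments for some $z\sim0$, and let $B$ be $\cD(u)$ or $\sup_b\|L_bg\|^2$ accordingly. Let $\cG_h^*$ be the event that $\tau_x\eta\in\cG_h$ for all $x\in\Lambda_{h^2}$ and $|y(\tau_x\eta)|\le h^2/3$ for all $x\in\Lambda_1$. For $h\ge h_0$ it depends on $\Lambda_{2h^3}$ and fails with probability at most $e^{-h/2}$. Lemma \ref{local}, summed in the first case over the positions of the two selected particles, gives $\mu(\mathbf 1_{\cG_h^*}f^2)\le e^{o(h)}B$. Hence $H=\min\{h\ge h_0:\eta\in\cG_h^*\}$ satisfies
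\begin{equation}\label{weighted}
\mu(e^{-\e H}f^2)\le C_\e B\qquad\text{for all }\e>0 .
\end{equation}
Take $h_*=h_0+\lceil(4K+4)\log r\rceil$ and $\e=1/(40K+40)$. The variable $Z=e^{\e H}\mathbf 1_{H\le h_*}$ has bounded mean, is at most $Cr^{1/10}$, and depends on $\Lambda_{2h_*^3}$.

Follow a shortest lattice path from $0$ to $z$. For \eqref{longb}, carry $\eta(0)$ forward along it by nearest neighbor exchanges, and then carry $\eta(z)$ back. In both cases the increment becomes a sum $\sum_nf_n(\eta_n)$ of at most $2dr$ terms. Each $f_n$ is a nearest neighbor increment, and $\eta_n$, the current configuration centered at the current point of the path, has law $\mu$.

A site other than $0$ and $z$ influences at most $Ch_*^3$ of the variables $Z(\eta_n)$. Conditionally on $\eta(0)$ and $\eta(z)$, the bounded differences inequality \cite{McD} shows that $\sum_nZ(\eta_n)\le Cr$ except with probability $Ce^{-\sqrt r}$. Also, all $H(\eta_n)\le h_*$ except with probability $Cr^{-2K}$. Outside these two exceptional events,
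\[
\Big(\sum_nf_n(\eta_n)\Big)^2\le Cr\sum_n(e^{-\e H}f_n^2)(\eta_n),
\]
and \eqref{weighted} concludes the proof.
\end{proof}

\section{An auxiliary dynamics}\label{aux}

The KA environment seen from an independent simple random walk has semigroup and Dirichlet form
\[
S_t=e^{t\Le}e^{t\Delta},\qquad \bD(f)=\frac12\sum_b\|L_bf\|^2+\sum_i\|\nabla_if\|^2 .
\]
Unlike $e^{tL}$, this semigroup commutes with translations. We have $\cD\le C\bD$, and the spectral theorem gives
\[
\|\nabla_iS_t\|\le t^{-1/2},\qquad \bD(S_tf)\le\|f\|^2/t,\qquad \|S_tf-f\|^2\le t\,\bD(f).
\]
For a kernel $p$ on $\Z^d$ write $p*f=\sum_zp(z)\tau_zf$. Let $Q_rf$ be the uniform average of $\tau_zf$ over $z\in\Lambda_r$. The kernel of $e^{t\Delta}$ has $\ell^2$ norm at most $Ct^{-d/4}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{onebond}
\|L_b(p*f)\|\le C\|p\|_2\,\bD(f)^{1/2},\qquad\text{hence}\quad\|L_bS_t\|=\|S_tL_b\|\le Ct^{-\gamma}.
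\end{equation}
If $f$ is centered and depends only on $\Lambda_k$, independence gives
\begin{equation}\label{clt}
\|p*f\|\le Ck^{d/2}\|p\|_2\|f\| .
\end{equation}
With \eqref{identity}, these bounds show that $\|S_tj_i\|+\|S_tV\|\le Ct^{-\gamma}$.

Let $E_k$ be the conditional expectation given the sites of $\Lambda_k$, and let $\cN=\sum_{k\ge2}(1-E_k)$. In the orthonormal basis $\phi_B=\prod_{x\in B}(\eta(x)-\rho)/\sqrt\kappa$, the operator $\cN$ multiplies $\phi_B$ by $(\max_{x\in B}|x|-2)_+$. Applying \eqref{clt} to $E_kf-\mu(f)$ and to each $(E_{2^{n+1}k}-E_{2^nk})f$, we get for $k\ge2\ell\ge2$
\begin{equation}\label{clt2}
\|p*(f-\mu(f))\|\le Ck^{d/2}\|p\|_2\big(\|f\|+e^{-k/\ell}\|e^{\cN/\ell}f\|\big).
\end{equation}

For $\ell\ge1$ define an approximate corrector, its normalized size, and an approximate diffusion coefficient:
\[
\chi=(\ell^{-2}-L)^{-1}V,\qquad a_\ell=\|\chi\|/\ell,\qquad D_\ell=\mu_0(c_{e_1})-\int_0^\infty e^{-t/\ell^2}\Phi(t)\,dt\in[D,1].
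\]
Put $\theta_y=\eta(0)c_y\,y_1$ for $y\sim0$, and $\theta_b=0$ for $b\not\ni0$. The family $\omega_b=\theta_b+\partial_b\chi$ is antisymmetric. Using reflection symmetry and the identity $\mu(\partial_{e_1}f)=-\ip{V,f}$, we find
\begin{equation}\label{omega}
\sum_b\omega_b=\ell^{-2}\chi,\qquad \mu(\omega_y)=\rho D_\ell\,y_1 .
\end{equation}
Let $|b|$ be the smaller norm of the two endpoints of $b$. By \eqref{speed},
\begin{equation}\label{crude}
\|\chi\|_\infty\le\ell^2,\qquad \osc_x\chi\le C\ell^2e^{-c|x|/\ell^2},\qquad \|\omega_b\|_\infty\le C\ell^2e^{-c|b|/\ell^2}.
\end{equation}

\begin{lemma}\label{loc}
Let $U_t$ be $e^{tL}$, $S_t$ or $e^{t\Delta}$, and let $0<\lambda\le1$.

(i) We have $\|e^{\lambda\cN}U_tf\|\le e^{C\lambda^2t}\|e^{\lambda\cN}f\|$. The operators $\partial_y$ and $\nabla_i$ are bounded for the norm $\|e^{\lambda\cN}\cdot\|$, uniformly in $\lambda$.

(ii) If $f$ is local and $\|U_tf\|\le Ct^{-\gamma}$, then $\|e^{\cN/\sqrt t}U_tf\|\le Ct^{-\gamma}$ for $t\ge1$.

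(iii) We have $\sum_b\|\omega_b\|\le C\ell^{d/2}$, and $\|Q_r\omega_y-\mu(\omega_y)\|\le C(\ell/r)^{d/2}$ for $y\sim0$.
\end{lemma}

\begin{proof}
Let $W=e^{\lambda\min(\cN,n)}$ and $w_k=e^{2\lambda\min((k-2)_+,n)}$, so that
\[
W^2=1+\sum_{k\ge2}(w_{k+1}-w_k)(1-E_k).
\]
Let $E_{k,b}$ be the conditional expectation given $\Lambda_k$, the endpoints of $b$ and their neighbors. It commutes with $L_b$, and $\|L_b\|\le2$. Therefore
\[
\ip{L_b(1-E_k)f,L_bf}\ge-2\|(E_{k,b}-E_k)f\|\,\|L_bf\| .
\]
The right side vanishes for $k\ge|b|+2$, and the left side equals $\|L_bf\|^2$ for $k<|b|$. Since $w_{k+1}-w_k\le C\lambda w_k$, Young's inequality gives
\[
\ip{L_bW^2f,L_bf}\ge\tfrac12w_{|b|}\|L_bf\|^2-C\lambda^2\sum_{k\in\{|b|,|b|+1\}}w_k\|(E_{k,b}-E_k)f\|^2 .
\]
A given $\phi_B$ survives $E_{k,b}-E_k$ for boundedly many of these pairs $(k,b)$, and only if $B\not\subset\Lambda_k$. So the last term, summed over $b$, is at most $C\lambda^2\|Wf\|^2$.

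Next let $J$ be $\partial_y$ or $\nabla_i$. Both $J$ and $J^*$ map the range of $E_k$ into that of $E_{k+1}$ for $k\ge2$, so $J$ is tridiagonal with respect to $\cN$. Hence $\|W^{\pm1}JW^{\mp1}-J\|\le C\lambda$, and
\[
\ip{JW^2f,Jf}\ge\tfrac12\|WJf\|^2-C\lambda^2\|Wf\|^2 .
\]
These inequalities give $\frac d{dt}\|WU_tf\|^2\le C\lambda^2\|WU_tf\|^2$. Letting $n\to\infty$ proves (i).

For (ii) put $N(t)=t^\gamma\|e^{\cN/\sqrt t}U_tf\|$. The Cauchy--Schwarz inequality and (i) give $N(4t)^2\le CN(t)$, so $N$ is bounded.

For (iii), note that $\ip{W^2\chi,(\ell^{-2}-L)\chi}=\ip{\chi,V}\le1$. With $\lambda=c/\ell$ and $c$ small, the inequalities above yield
\[
\sum_{b\not\ni0}e^{2\lambda|b|}\|\omega_b\|^2+\sum_{y\sim0}\|e^{\lambda\cN}\omega_y\|^2\le C .
\]
The two claims follow from the Cauchy--Schwarz inequality and \eqref{clt2}.
\end{proof}

We now extend a function of small energy on $\Omega_0$ to a function of small energy on $\Omega$.

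\begin{lemma}\label{ext}
Fix $K$. Let $u$ be bounded on $\Omega_0$, let $r\ge1$, and put $\Theta=\cD(u)^{1/2}+r^{-K}\|u\|_\infty$. There is a bounded $v_1$ with $\bD(v_1)\le C\Theta^2$ such that $v=Q_rv_1$ satisfies
\[
\|u-\eta(0)v\|\le Cr\Theta,\qquad \|Q_ru-\rho v\|\le Cr\Theta+Cr^{-1/4}\|u\| .
\]
Moreover, for $t\ge1$,
\begin{equation}\label{star}
\|u-\rho^{-1}\eta(0)S_tu\|\le C\sqrt{t\,\cD(u)}+Ct^{-1/16}\|u\|+Ct^{-d}\|u\|_\infty .
\end{equation}
\end{lemma}

\begin{proof}
Write $\Lambda=\Lambda_r$. For a set $I$ with $|I|=|\Lambda|$ define
\[
U_I=\frac{\sum_{z\in I}\tau_zu}{\max\{\sum_{z\in I}\eta(z),\ \rho|\Lambda|/2\}},
\]
and let $v_1=Q_rU_\Lambda$. The event $|Q_r\eta(0)-\rho|\le\rho r^{-1/4}/4$ fails with probability at most $Ce^{-cr}$. Off this event we use only $|U_I|\le\|u\|_\infty$. On it, $U_\Lambda$ is a convex combination of the $\tau_z\tilde u$, $z\in\Lambda$, with weights at most $Cr^{-d}$. So \eqref{longa} gives
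\begin{equation}\label{close}
\|\tau_xU_\Lambda-\tau_z\tilde u\|\le Cr\Theta\qquad\text{for }|x|,|z|\le3r .
\end{equation}
On the same event $Q_ru=U_\Lambda\,Q_r\eta(0)$. The two bounds on $v$ follow. So does $\|\nabla_iv_1\|\le C\Theta$, because $(2r+1)\nabla_iQ_r$ is an average of translates of $\tau_{(2r+1)e_i}-1$.

It remains to bound $\sum_b\|L_bU_\Lambda\|^2$, which dominates $\sum_b\|L_bv_1\|^2$. Following each particle through the exchange, we get
\[
|L_bU_\Lambda|\le Cr^{-d}\sum_{z\in\Lambda_{r+1}}|\tau_z\partial_{b-z}u|+c_b\,|U_{\Lambda^b}-U_\Lambda| .
\]
The first term contributes at most $C\cD(u)$. The second vanishes unless $b$ is one of the $O(r^{d-1})$ bonds leaving $\Lambda$. For these, on the above event and for large $r$, it is at most $Cr^{-d}|\tau_z\tilde u-U_\Lambda|$, where $z$ is the occupied endpoint. By \eqref{close} it contributes at most $C\Theta^2$. For bounded $r$ this last bound is trivial.

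Finally, take $r=\lceil t^{1/4}\rceil$ and $K=4d+2$. Then \eqref{star} follows from
\[
\|S_tu-\rho v\|\le\|S_t(u-Q_ru)\|+\|Q_ru-\rho v\|+\|S_tv-v\|
\]
and $\|S_t(1-Q_r)\|\le Cr/\sqrt t$.
\end{proof}

\section{Comparison of the two dynamics}\label{comparison}

The purpose of this section is to prove the following result.

\begin{theorem}\label{compa}
For $t\ge1$ we have $\|e^{\cN/\sqrt t}u_t\|\le Ct^{-\gamma}$. Moreover, for each $\e\in(0,1)$,
\[
\lim_{t_0\to\infty}\limsup_{T\to\infty}\ T^\gamma\big\|S_{\e T}\big(u_T-e^{(T-t_0)(\Le+D\Delta)}u_{t_0}\big)\big\|=0 .
\]
\end{theorem}

In view of \eqref{identity}, we have to replace $\partial_{e_i}u$ by a multiple of $\nabla_iu$. We use a corrector on a scale $\ell$ so small that the bounds \eqref{crude} are harmless.

\begin{lemma}\label{comm}
There is $\beta=\beta(d)>0$ with the following property. Let $R$ be large and $R^{\beta/2}\le\ell\le R^\beta$. Let $u$ be quasi-local on $\Omega_0$, with $\|u\|\le1$, $\|Lu\|\le R^{-2}$ and $\|u\|_\infty\le R^{3d}$. Then
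\[
\|S_{R^2}(\partial_{e_i}u-D_\ell\nabla_iu)\|\le CR^{-1}\big(a_\ell^{1/2}+R^{-c}\big).
\]
\end{lemma}

\begin{proof}
By symmetry take $i=1$. We may assume that the left side exceeds $R^{-2}$. It then equals $\ip{\partial_{e_1}u-D_\ell\nabla_1u,G}$, where $G=S_{R^2}G_0$, $\|G_0\|=1$ and $\|G_0\|_\infty\le CR^{3d+2}$. Both $\cD(u)$ and $\bD(G)$ are at most $R^{-2}$.

We first show that, with $[f]=\|f\|_\infty+\sum_x\osc_xf$,
\begin{equation}\label{product}
\|fG\|\le\|f\|+C[f]R^{-1/4}.
\end{equation}
By Jensen's inequality, $\|fG\|^2\le\ip{e^{R^2\Delta}(f^2),(e^{R^2\Le}G_0)^2}$. The oscillations of $e^{R^2\Delta}(f^2)$ have $\ell^2$ norm at most $C[f]^2R^{-d/2}$. By the bounded differences inequality, this function exceeds $\|f\|^2+[f]^2R^{-1/2}$ with probability at most $e^{-cR}$. As $G_0$ is polynomially bounded, \eqref{product} follows.

Let $r=\lceil\ell\min(1+a_\ell^{-1/2},R^\beta)\rceil$. Take $v_1$ and $v$ from Lemma \ref{ext}, with $K$ so large that $\Theta\le2/R$. Call a term \emph{negligible} if it is $O(r^pR^{-5/4})$ with $p$ depending only on $d$. We choose $\beta$ so that the negligible terms below are $O(R^{-9/8})$. Define
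\[
I(f)=\frac12\sum_b\ip{\omega_b\,\partial_bf,G}.
\]

\emph{Step 1: from $\partial_{e_1}u$ to $I(u)$.} By reversibility,
\[
\frac12\sum_b\ip{\theta_b\,\partial_bu,G}=\ip{\partial_{e_1}u,G}+\frac12\ip{\partial_{e_1}u,\partial_{e_1}G},
\]
and the last term is $O(R^{-2})$. Formula \eqref{ibp} with $\alpha_b=\partial_bu$ and $f=\chi$ gives $|\sum_b\ip{\partial_bu\,\partial_b\chi,G}|\le C\|\chi\|_\infty R^{-2}$. Thus $\ip{\partial_{e_1}u,G}-I(u)$ is negligible.

\emph{Step 2: from $I(u)$ to $I(v)$.} By \eqref{ibp} and \eqref{omega},
\[
I(u-v)=-\ell^{-2}\ip{\chi G,u-v}-\frac12\sum_b\ip{\omega_b\,\partial_bG,u-v}.
\]
Only values on $\Omega_0$ matter here, and $\|u-\eta(0)v\|\le Cr/R$. The second term is negligible by \eqref{crude}. By \eqref{product}, the first is at most $C(r/\ell)a_\ell/R$ in absolute value, up to a negligible term.

\emph{Step 3: evaluation of $I(v)$.} We have $\partial_bv=\eta(0)L_bv$ for $b\not\ni0$, and
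\[
\partial_yv=\eta(0)L_y\tau_yv+\eta(0)c_y\,Q_rF_y,\qquad F_y=(\tau_y-1)v_1,\qquad\|F_y\|\le C/R .
\]
By \eqref{onebond}, the functions $L_bv$ and $L_y\tau_yv$ have norm at most $Cr^{-d/2}/R$. We bound $\sum_b\|\omega_bG\|$ by using \eqref{product} and Lemma \ref{loc}(iii) for $|b|\le\ell^3$, and \eqref{crude} for the other bonds. These functions therefore contribute $O((\ell/r)^{d/2}/R)$ to $I(v)$, up to a negligible term.

What remains is $\frac12\sum_y\ip{F_y,Q_r(\omega_yG)}$. Since $\|\tau_zG-G\|\le Cr/R$ for $z\in\Lambda_r$, replacing $Q_r(\omega_yG)$ by $(Q_r\omega_y)G$ costs a negligible term. By \eqref{product} and Lemma \ref{loc}(iii), replacing $Q_r\omega_y$ by $\rho D_\ell y_1$ costs $O((\ell/r)^{d/2}/R)$ and a negligible term. Replacing $G$ by $Q_rG$ is again negligible. We are left with
\[
\tfrac12\rho D_\ell\ip{(\tau_{e_1}-\tau_{-e_1})v,G}=\rho D_\ell\ip{\nabla_1v,G}+\tfrac12\rho D_\ell\ip{\nabla_1v,\nabla_1G},
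\]
whose last term is $O(R^{-2})$.

\emph{Step 4: from $\rho v$ back to $u$.} By Lemma \ref{ext},
\[
\ip{\nabla_1(\rho v-u),G}=\ip{\rho v-Q_ru,\nabla_1^*G}+\ip{u,(Q_r-1)\nabla_1^*G}=O\big(rR^{-2}+r^{-1/4}R^{-1}\big).
\]
The total error is at most $CR^{-1}\big((r/\ell)a_\ell+\ell/r+R^{-c}\big)$. As $a_\ell\le1$, the choice of $r$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{compa}]
Fix $\e\in(0,1)$; constants may depend on it. Since $\int x^{-1}\nu(dx)\le1$, we have $\|u_t\|\le Ct^{-1/2}$ and
\[
\sum_{n\ge0}a_{2^n}^2=\rho\int\sum_{n\ge0}\frac{4^{-n}}{(4^{-n}+x)^2}\,\nu(dx)\le C .
\]
For $\sigma$ larger than some $\sigma_0$, put $R^2=\e\sigma/4$. Let $\ell(\sigma)$ minimize $a_\ell$ among the powers of $2$ in $[R^{\beta/2},R^\beta]$, so that $a_{\ell(\sigma)}^2\le C/\log\sigma$. Let $\hat D(\sigma)=D_{\ell(\sigma)}$ for $\sigma\ge\sigma_0$ and $\hat D(\sigma)=D$ otherwise, and put
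\[
\Xi_{i,\sigma}=\partial_{e_i}u_\sigma-\hat D(\sigma)\nabla_iu_\sigma .
\]
Lemma \ref{comm}, applied to $u_\sigma/(\|u_{\sigma/2}\|+\sigma^{-d})$, gives for $\sigma\ge\sigma_0$
\begin{equation}\label{Xi}
\|S_{\e\sigma/4}\,\Xi_{i,\sigma}\|\le C\delta(\sigma)\,\sigma^{-1/2}\big(\|u_{\sigma/2}\|+\sigma^{-d}\big),\qquad\delta(\sigma)=(\log\sigma)^{-1/4}.
\end{equation}
By Lemma \ref{loc}(i), $\|e^{\cN/\sqrt\sigma}S_{\e\sigma/4}\Xi_{i,\sigma}\|\le C$. Let $T\ge\sigma$, and apply \eqref{clt2} with $k=\lceil\sqrt\sigma\log^2\sigma\rceil$ and the kernel of $e^{\e T\Delta/2}$. This gains a factor $C\min\{1,(k^2/T)^{d/4}\}$. Since $\nabla_i^*$ kills constants, we obtain for every $\alpha\in(0,d/4]$
\begin{equation}\label{Xi2}
\|\nabla_i^*S_{\e T}\Xi_{i,\sigma}\|\le CT^{-1/2-\alpha}\sigma^{\alpha-1/2}(\log\sigma)^{4\alpha}\big(\delta(\sigma)\|u_{\sigma/2}\|+\sigma^{-d}\big).
\end{equation}
For $\sigma\le\sigma_0$ the left side is at most $CT^{-\gamma}$, again by \eqref{clt2}.

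By \eqref{identity},
\[
\frac{d}{d\sigma}u_\sigma=(\Le+\hat D(\sigma)\Delta)u_\sigma+\sum_i\nabla_i^*(L_{e_i}u_\sigma-\Xi_{i,\sigma}).
\]
The propagators of $\Le+\hat D(\sigma)\Delta$ are contractions commuting with $S_{\e T}$. So Duhamel's formula and \eqref{onebond} give
\begin{equation}\label{duhamel}
\|S_{\e T}u_T\|\le\|S_{\e T}V\|+CT^{-1/2-\gamma}\int_0^T\|u_\sigma\|\,d\sigma+\sum_i\int_0^T\|\nabla_i^*S_{\e T}\Xi_{i,\sigma}\|\,d\sigma .
\end{equation}
The first two terms are $O(T^{-\gamma})$. Next, $\cD(u_T)\le\|u_{T/2}\|^2/T$, and the constant in \eqref{star} does not depend on $\e$. So for a small fixed $\e$ and large $T$,
\[
\|u_T\|\le C\|S_{\e T}u_T\|+2^{-\gamma-1}\|u_{T/2}\|+CT^{-d}.
\]
Put $N(T)=\sup_{t\le T}t^{1/2+\alpha}\|u_t\|$. Combining this with \eqref{Xi2} and \eqref{duhamel}, and absorbing $N(T)/2$ on the left, we get
\begin{equation}\label{gronwall}
N(T)\le C+C\int_{\sigma_0}^T(\log\sigma)^{4\alpha}\delta(\sigma)\,N(\sigma)\,\frac{d\sigma}\sigma .
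\end{equation}

We use this inequality twice. With $\alpha=1/32$, Gronwall's lemma gives $N(T)=T^{o(1)}$, so $\|u_t\|\le Ct^{-1/2-1/64}$. It follows that $a_\ell+|D_\ell-D|\le C\ell^{-1/32}$. Hence \eqref{Xi}--\eqref{gronwall} also hold with $\hat D\equiv D$ and $\delta(\sigma)=\sigma^{-c}$. Now $\alpha=d/4$ in \eqref{gronwall} gives $\|u_t\|\le Ct^{-\gamma}$, and Lemma \ref{loc}(ii) gives the first claim.

For the second claim, use Duhamel's formula on $[t_0,T]$ with $\hat D\equiv D$ and any $\e$. The middle term of \eqref{duhamel} is now $o(T^{-\gamma})$. By \eqref{Xi2}, the last term, integrated from $t_0$, is at most $Ct_0^{-c}T^{-\gamma}$.
\end{proof}

\begin{lemma}\label{C1}
We have $|\frac d{d\rho}\Phi(t)|\le C(1+t)^{-5/4}$. Hence $D$ is $C^1$, and $D_\ell'\to D'$ as $\ell\to\infty$.
\end{lemma}

\begin{proof}
We have $\kappa\frac d{d\rho}\Phi(2t)=\sum_{x\ne0}\mu_0(u_t^2(\eta(x)-\rho))$, which is bounded for bounded $t$ by \eqref{speed}. Let $t$ be large and $k=\sqrt t\log^2t$. A term with $|x|>k$ is at most $C\|(1-E_{|x|-1})u_t\|\le Ce^{-|x|/\sqrt t}$. By Hoeffding's inequality, $|\sum_{0<|x|\le k}(\eta(x)-\rho)|\le k^{d/2}\log t$ except with probability $Ce^{-c\log^2t}$. The whole sum is therefore $O(k^{d/2}t^{-2\gamma}\log t)=O(t^{-5/4})$.
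\end{proof}

\section{Long time behavior of the auxiliary dynamics}\label{longtime}

From now on, $f_T\approx g_T$ means that $\|f_T-g_T\|=o(T^{-\gamma})$ as $T\to\infty$.

Let $\cH$ be the closed span of the $\phi_B$ such that $0$ is the lexicographically largest point of $B$. The spaces $\tau_x\cH$ are mutually orthogonal and span the centered functions. So $\|p*F\|=\|p\|_2\|F\|$ for $F\in\cH$, and a centered $w$ has a unique expansion $w=\sum_x\tau_xw^x$ with $w^x\in\cH$. Define
\[
M_0w=\sum_xw^x,\qquad M_iw=\sum_xx_iw^x,\qquad \fm_i(w)=\frac1\kappa\sum_xx_i\ip{w,\eta(x)-\rho}.
\]
Then $\|M_0w\|^2=\iip{w,w}$, and the part of degree one of $M_iw$ is $\fm_i(w)(\eta(0)-\rho)$. By the Cauchy--Schwarz inequality, for $\ell\ge1$,
\begin{equation}\label{moments}
|\fm(w)|+\sum_x|x|\,\|w^x\|+\frac1\ell\sum_x|x|^2\|w^x\|\le C\ell^{1+d/2}\|e^{\cN/\ell}w\| .
\end{equation}
Summation by parts and the identity $\Le\eta(0)=\sum_i\nabla_i^*j_i$ give, for quasi-local $F$ not depending on $\rho$,
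\begin{equation}\label{rules}
\fm_1(\nabla_i^*F)=-\mathbf 1_{i=1}\,\mu(F)',\qquad \fm_1(\Le F)=\frac{\iip{F,j_1}}\kappa .
\end{equation}
In particular $\fm_1(\Delta F)=0$. A direct computation gives $\fm_1(j_1)=-\mu(c_{e_1})/(2\kappa)$.

\begin{lemma}\label{dipole}
Let $w=w_T$ be centered and uniformly bounded, and let $1\le\ell=\ell_T=o(\sqrt T)$. Suppose that $\|e^{\cN/\ell}w\|\le C\ell^{-1-d/2}$ and $\iip{w,w}=o(1/T)$. Then
\[
S_Tw\approx\sum_i\fm_i(w)\,S_T\nabla_i\eta(0).
\]
\end{lemma}

\begin{proof}
For $F\in\cH$, Parseval's identity on $\Z^d$ gives
\[
\Big\|S_T\Big(\tau_x-1-\sum_ix_i\nabla_i\Big)F\Big\|\le C|x|^2T^{-1/2-\gamma}\|F\| .
\]
So \eqref{moments} implies $S_Tw\approx S_TM_0w+\sum_i\nabla_iS_TM_iw$, and $S_TM_0w\approx0$ by assumption.

Choose integers $k,r$ with $\ell=o(k)$, $k=o(r)$ and $T^{1/4}\le r=o(\sqrt T)$. By \eqref{moments} at scale $2\ell$, we have $\|M_i(1-E_k)w\|\to0$. Let $F$ be the part of degree at least two of $M_iE_kw$. Then $F\in\cH$ depends only on $\Lambda_{2k}$, and $\|F\|\le C$, $\|F\|_\infty\le Ck^{d+1}$. It suffices to show that $\|S_tF\|=o(t^{-d/4})$ for $t=T/2$.

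Let $\Lambda=\Lambda_{2r}$, and let $P$ be the orthogonal projection which averages over the permutations of $\Lambda$. As $PQ_rF=PF$,
\[
F=(1-Q_r)F+PF+(1-P)Q_rF .
\]
The first term satisfies $\|S_t(1-Q_r)F\|\le Crt^{-\gamma}=o(t^{-d/4})$.

In degree $n\ge2$, the sets $B$ occurring in $F$ contain $0$ and lie in $\Lambda_{2k}$. Among the subsets of $\Lambda$ of size $n$, they form a fraction at most $n|\Lambda|^{-1}(|\Lambda_{2k}|/|\Lambda|)^{n-1}\le Ck^dr^{-2d}$. By the Cauchy--Schwarz inequality, $\|PF\|\le Ck^{d/2}r^{-d}$. Then \eqref{clt} gives $\|S_tPF\|\le C(k/r)^{d/2}t^{-d/4}$.

Finally, either $\|S_t(1-P)Q_rF\|\le t^{-d}$, or this norm equals $\ip{Q_rF,(1-P)G}$ with $G=S_tG_0$, $\|G_0\|=1$ and $\|G_0\|_\infty\le t^C$. The spectral gap of the Bernoulli--Laplace model \cite{DS}, followed by \eqref{longb} and \eqref{onebond}, gives
\[
\|(1-P)G\|^2\le\frac C{|\Lambda|}\sum_{x,y\in\Lambda}\|G(\eta^{xy})-G\|^2\le Cr^{d+2}t^{-2\gamma}.
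\]
Since $\|Q_rF\|\le Cr^{-d/2}$, the third term also contributes $O(rt^{-\gamma})$.
\end{proof}

\begin{proposition}\label{fick}
We have $S_Tj_i\approx-\De S_T\nabla_i\eta(0)$. Moreover, for fixed $\e>0$ and uniformly in $t\le T$,
\[
S_{\e T}\,e^{t\Le}\nabla_i\eta(0)\approx S_{\e T}\,e^{t\De\Delta}\nabla_i\eta(0).
\]
\end{proposition}

\begin{proof}
By symmetry consider $j_1$. Since $t\,\Pe(t)\to0$, we can choose $t=t(T)\to\infty$ with $t=o(T)$ and $T\,\Pe(2t)\to0$. Put $w=S_tj_1$, so that $\iip{w,w}=\Pe(2t)$. By Lemma \ref{loc}(ii), Lemma \ref{dipole} applies with $\ell=\sqrt t$. Reflection symmetry gives $\fm_i(w)=0$ for $i\ne1$, and by \eqref{rules}
\[
\fm_1(w)=\fm_1(j_1)+\frac1\kappa\int_0^t\Pe(\sigma)\,d\sigma\longrightarrow-\De .
\]
Thus $S_{T+t}j_1\approx-\De S_T\nabla_1\eta(0)$. As $\|(S_t-1)S_{T/2}\|\le Ct/T$, the first claim follows. For the second, write
\[
(e^{t\Le}-e^{t\De\Delta})\eta(0)=\int_0^te^{\sigma\Le}e^{(t-\sigma)\De\Delta}\sum_n\nabla_n^*\big(j_n+\De\nabla_n\eta(0)\big)\,d\sigma .
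\]
After we apply $\nabla_iS_{\e T}$, the first claim shows that the integrand has norm $o(T^{-1-\gamma})$, uniformly in $\sigma$.
\end{proof}

By \eqref{identity} and Duhamel's formula, for each fixed $t$ there are quasi-local functions $F_i$ such that
\begin{equation}\label{decomp}
u_t=e^{t\Le}j_1+\sum_i\nabla_i^*F_i,\qquad\text{and hence}\quad\iip{u_t,j_1}=\Pe(t).
\end{equation}

\section{Positivity of the amplitude and proof of Theorem \ref{mainth}}\label{amplitude}

The last ingredient is an inequality between the two diffusion coefficients. It rests on the fact that removing a particle never forbids the jump of another.

\begin{proposition}\label{positive}
We have $D'\le-D^2$ and $\De\ge D+\kappa D'$.
\end{proposition}

\begin{proof}
Fix $\ell$. By \eqref{ibp} and \eqref{omega}, every bounded $F$ satisfies
\begin{equation}\label{harm}
\frac12\sum_b\ip{\omega_b,\partial_bF}+\ell^{-2}\ip{\chi,F}=0 .
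\end{equation}
When $\eta(x)=1$, put $\psi(x,\eta)=x_1+\chi(\tau_x\eta)$. Define a vector $J^x(\eta)$, indexed by the bonds and one extra symbol $*$, by
\[
\sqrt2\,J^x_b=\tau_x\omega_{b-x}=c_b\,[\psi(x^b,\eta^b)-\psi(x,\eta)],\qquad J^x_*=\ell^{-1}\tau_x\chi .
\]
Extend $J^x$ to $\Omega$ so that it does not depend on $\eta(x)$. For $y\ne x$, let $J^{xy}$ be its value with $y$ filled, and let $J^{xy}-K^{xy}$ be its value with $y$ emptied. We write $(J^{0y},K^{y0})=\sum_{y\ne0}\mu(J^{0y}\cdot K^{y0})$, and similarly for other pairs. All such sums converge absolutely, by \eqref{crude} and because $\chi$ is centered.

\emph{Orthogonality.} For occupied sites $x\ne y$, let $\zeta(x,y,\eta)$ be $\psi(x,\eta)$ minus its value with $y$ emptied. If $c_b(\eta)=1$, then
\[
\sqrt2\,K_b^{xy}=\zeta(x^b,y^b,\eta^b)-\zeta(x,y,\eta).
\]
Indeed, if $y\notin b$, the jump is still allowed after emptying $y$. If $y\in b$, both endpoints are then empty and the exchange does nothing. Taking $F=\sum_{y\ne0}\eta(y)\zeta(0,y,\eta)$ and $F=\sum_{y\ne0}\eta(y)\zeta(y,0,\eta)$ in \eqref{harm}, and using translation invariance, we get
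\begin{equation}\label{orth}
(J^{0y},K^{0y})=(J^{0y},K^{y0})=(K^{0y},J^{y0})=0 .
\end{equation}

\emph{The derivative.} Taking $F=\chi$ in \eqref{harm} gives $\mu(|J^0|^2)=D_\ell$. Since $J^0$ does not depend on $\rho$, differentiation and \eqref{orth} give
\[
D_\ell'=\sum_{y\ne0}\mu\big(|J^{0y}|^2-|J^{0y}-K^{0y}|^2\big)=-(K^{0y},K^{0y}).
\]
For $y=\pm e_1$ and $b=\{0,y\}$ we have $J_b^{0y}=0$. Hence $\mu((K_b^{0y})^2)\ge\mu(J_b^0)^2=D_\ell^2/2$, and $D_\ell'\le-D_\ell^2$.

\emph{The bulk coefficient.} Let $\vartheta_b=\tau_xj_1$ if $b=\{x,x+e_1\}$, and $\vartheta_b=0$ for bonds in other directions. On $\Omega_0$,
\[
\sqrt2\sum_y\eta(y)J_b^y=\vartheta_b+\sum_yL_b\tau_y\chi .
\]
Use \eqref{harm} with $F=\sum_{y\in\Lambda_n}\tau_y\chi$ and let $n\to\infty$. The difference between $\partial_bF$ and $\eta(0)L_bF$ vanishes unless $b\ni0$. In that case it involves only $O(n^{d-1})$ centered translates of $\chi$ at distance about $n$, so its contribution tends to $0$. Since $\eta(0)\vartheta_b$ is antisymmetric, we obtain
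\[
\sum_y\mu\big(\eta(0)\eta(y)J^0\cdot J^y\big)=\frac12\sum_b\ip{\omega_b,\vartheta_b}=\frac12\mu(c_{e_1})-\iip{\chi,j_1}=:\kappa D_{{\rm env},\ell}.
\]
The left side is $\rho D_\ell+\rho^2(J^{0y},J^{y0})$. By \eqref{decomp}, $D_{{\rm env},\ell}\to\De$ as $\ell\to\infty$.

\emph{Conclusion.} The sum $\sum_y\mu(J^0\cdot J^y)$ is the limit of $|\Lambda_n|^{-1}\mu(|\sum_{y\in\Lambda_n}J^y|^2)$, so it is non-negative. We average first over $\eta(0)$ and $\eta(y)$, then use \eqref{orth} and the Cauchy--Schwarz inequality:
\begin{align*}
0&\le D_\ell+\big(J^{0y}-(1-\rho)K^{0y},\ J^{y0}-(1-\rho)K^{y0}\big)\\
&\le D_\ell+\frac{(1-\rho)D_{{\rm env},\ell}-D_\ell}\rho-(1-\rho)^2D_\ell' .
\end{align*}
This says that $D_{{\rm env},\ell}\ge D_\ell+\kappa D_\ell'$. Let $\ell\to\infty$ and use Lemma \ref{C1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainth}]
Lemma \ref{C1} gives the regularity of $D$. Proposition \ref{positive} gives
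\[
\De-(\rho D)'\ge(\kappa-\rho)D'=-\rho^2D'\ge\rho^2D^2 .
\]

Put $\bar D=D+\De>0$ and, for $m\in\mathbb R^d$,
\[
g_T^m=e^{T\bar D\Delta}\sum_im_i\nabla_i\eta(0).
\]
This is a linear function of the occupation variables. Fourier analysis gives $\bD(g_T^m)\le C|m|^2T^{-1-2\gamma}$ and, for $m\ne0$,
\begin{equation}\label{gnorm}
\rho^{-1}\|\eta(0)g_T^m\|^2\sim\|g_T^m\|^2\sim\frac{\kappa|m|^2}{4\bar DT\,(8\pi\bar DT)^{d/2}} .
\end{equation}

Fix $t_0$ and decompose $u_{t_0}$ as in \eqref{decomp}. Apply Proposition \ref{fick} to the first term, noting that $\|(e^{t_0\Le}-1)S_{T/2}\|\to0$. Apply Lemma \ref{dipole}, with $\ell$ constant, to the second. We find a vector $m(t_0)$ such that $S_Tu_{t_0}\approx\sum_im_i(t_0)S_T\nabla_i\eta(0)$. By the second part of Proposition \ref{fick} and Theorem \ref{compa}, for every $\e\in(0,1)$,
\[
\lim_{t_0\to\infty}\limsup_{T\to\infty}\ T^\gamma\big\|S_{\e T}\big(u_T-g_T^{m(t_0)}\big)\big\|=0 .
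\]
We have $\|S_{\e T}g_T^m-g_T^m\|\le C\sqrt\e\,|m|T^{-\gamma}$. Taking $\e$ small and using \eqref{gnorm}, we see that $m(t_0)$ is Cauchy. Its limit $m$ satisfies $S_{\e T}u_T\approx S_{\e T}g_T^m$ for every $\e$. Now apply \eqref{star} with $t=\e T$, and let $T\to\infty$ and then $\e\to0$. This gives
\begin{equation}\label{profile}
u_T\approx\rho^{-1}\eta(0)\,g_T^m .
\end{equation}

It remains to identify $m$. Let $f_T$ be the difference of the two sides of \eqref{profile}. By Theorem \ref{compa} and Lemma \ref{loc}(ii), $\|e^{c\cN/\sqrt T}f_T\|=O(T^{-\gamma})$. With \eqref{profile} and the Cauchy--Schwarz inequality, this gives $\|e^{c\cN/(2\sqrt T)}f_T\|=o(T^{-\gamma})$. So $\fm(f_T)\to0$ by \eqref{moments}, that is, $\fm(u_T)\to m$.

Reflection symmetry gives $m_i=0$ for $i\ne1$. From \eqref{identity}, \eqref{rules}, \eqref{decomp} and $\mu(\partial_{e_1}u_t)=-\rho\,\Phi(t)$, we get
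\[
\fm_1(V)=-\frac{\mu(c_{e_1})}{2\kappa}+\frac d{d\rho}\big(\rho\,\mu_0(c_{e_1})\big),\qquad
\frac d{dt}\fm_1(u_t)=\frac{\Pe(t)}\kappa-\frac d{d\rho}\big(\rho\,\Phi(t)\big).
\]
Integrating in time with the help of Lemma \ref{C1}, we find $m_1=(\rho D)'-\De$. Finally $\Phi(2T)=\rho^{-1}\|u_T\|^2$, so \eqref{profile} and \eqref{gnorm} give
\[
\Phi(t)\sim\frac{\kappa\,m_1^2}{2\rho^2\,\bar Dt\,(4\pi\bar Dt)^{d/2}}=A\,t^{-1-d/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The expansions follow by inserting Theorem \ref{mainth} in \eqref{msd}. For the last claim we follow Derriennic and Lin \cite{DL}. By their ergodic theorem, the partial sums of a stationary sequence are almost surely $o(\sqrt n)$ if their $L^2$ norm is $O(n^\alpha)$ for some $\alpha<1/2$. This applies to $Y_n$, and likewise in the other coordinates. The displacement during a unit time interval is dominated by a Poisson variable, so it suffices to consider the martingale part at integer times. Its increments are stationary, ergodic and square integrable. By Birkhoff's theorem, the conditional variance and Lindeberg conditions of the martingale invariance principle hold almost surely, and therefore for $\mu_0$-almost every initial configuration.
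\end{proof}

\begin{thebibliography}{99}

\bibitem{vBK} H. van Beijeren, R. Kutner, \emph{Mean square displacement of a tracer particle in a hard-core lattice gas}. Phys. Rev. Lett. 55 (1985).

\bibitem{BT} O. Blondel, C. Toninelli, \emph{Kinetically constrained lattice gases: tagged particle diffusion}. Ann. Inst. Henri Poincar\'e Probab. Stat. 54 (2018), 2335--2348.

\bibitem{CMRT} N. Cancrini, F. Martinelli, C. Roberto, C. Toninelli, \emph{Kinetically constrained lattice gases}. Comm. Math. Phys. 297 (2010), 299--344.

\bibitem{DFGW} A. De Masi, P. A. Ferrari, S. Goldstein, W. D. Wick, \emph{An invariance principle for reversible Markov processes}. J. Stat. Phys. 55 (1989), 787--855.

\bibitem{DL} Y. Derriennic, M. Lin, \emph{Fractional Poisson equations and ergodic theorems for fractional coboundaries}. Israel J. Math. 123 (2001); \emph{The central limit theorem for Markov chains started at a point}. Probab. Theory Related Fields 125 (2003).

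\bibitem{DS} P. Diaconis, M. Shahshahani, \emph{Time to reach stationarity in the Bernoulli--Laplace diffusion model}. SIAM J. Math. Anal. 18 (1987).

\bibitem{DGO} M. Duerinckx, A. Gloria, F. Otto, \emph{The structure of fluctuations in stochastic homogenization}. Comm. Math. Phys. 377 (2020).

\bibitem{ES} A. Ertul, A. Shapira, \emph{Self-diffusion coefficient in the Kob--Andersen model}. Electron. Commun. Probab. 26 (2021), no. 3.

\bibitem{FGW} T. Funaki, C. Gu, H. Wang, \emph{Quantitative homogenization and hydrodynamic limit of non-gradient exclusion process}. arXiv:2404.12234.

\bibitem{GGM} A. Giunti, C. Gu, J.-C. Mourrat, \emph{Quantitative homogenization of interacting particle systems}. Ann. Probab. 50 (2022).

\bibitem{GNO} A. Gloria, S. Neukamm, F. Otto, \emph{Quantification of ergodicity in stochastic homogenization: optimal bounds via spectral gap on Glauber dynamics}. Invent. Math. 199 (2015).

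\bibitem{GO} A. Gloria, F. Otto, \emph{The corrector in stochastic homogenization: optimal rates, stochastic integrability, and fluctuations}. arXiv:1510.08290.

\bibitem{JLQY} E. Janvresse, C. Landim, J. Quastel, H.-T. Yau, \emph{Relaxation to equilibrium of conservative dynamics I: zero-range processes}. Ann. Probab. 27 (1999).

\bibitem{KV} C. Kipnis, S. R. S. Varadhan, \emph{Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions}. Comm. Math. Phys. 104 (1986), 1--19.

\bibitem{KA} W. Kob, H. C. Andersen, \emph{Kinetic lattice-gas model of cage effects in high-density liquids and a test of mode-coupling theory of the ideal-glass transition}. Phys. Rev. E 48 (1993).

\bibitem{MST} F. Martinelli, A. Shapira, C. Toninelli, \emph{Diffusive scaling of the Kob--Andersen model in $\Z^d$}. Ann. Inst. Henri Poincar\'e Probab. Stat. 56 (2020).

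\bibitem{McD} C. McDiarmid, \emph{On the method of bounded differences}. In Surveys in Combinatorics, Cambridge Univ. Press, 1989.

\bibitem{Q} J. Quastel, \emph{Diffusion of color in the simple exclusion process}. Comm. Pure Appl. Math. 45 (1992), 623--679.

\bibitem{Sch} R. H. Schonmann, \emph{On the behavior of some cellular automata related to bootstrap percolation}. Ann. Probab. 20 (1992), 174--193.

\bibitem{Sh} A. Shapira, \emph{Hydrodynamic limit of the Kob--Andersen model}. arXiv:2003.08495.

\bibitem{S} H. Spohn, \emph{Large scale dynamics of interacting particles}. Springer, 1991.

\bibitem{TBF} C. Toninelli, G. Biroli, D. S. Fisher, \emph{Cooperative behavior of kinetically constrained lattice gas models of glassy dynamics}. J. Stat. Phys. 120 (2005), 167--238.

\end{thebibliography}
\end{document}
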